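# Rational points on curves: the leading constant and the logarithms in Walsh's bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Walsh proved that an integral projective curve of degree $d$ has $O_{d,n}(B^{2/d})$ rational points of height at most $B$. We sharpen this in three ways. First, the count is at most $c\,d\,B^{2/d}+O_d(1)$ with $c$ absolute, and the factor $d$ is optimal. Second, for all heights it is $O_n(d^2B^{2/d}(\log 2B)^2)$; the best previous exponent of the logarithm was 12. Third, we remove the factor $\log\|f\|$ from Walsh's theorem on hypersurfaces, in arbitrary boxes. This gives the Bombieri–Pila bound in the sharp form $O_d(B^{1/d})$.

## 1. Introduction

Let $C\subset\mathbb P^n_{\mathbb Q}$ be an integral curve of degree $d$. For $B\ge1$, let $N(C,B)$ be the number of its rational points of height at most $B$.

### Known results

Building on Bombieri–Pila [BP], Heath-Brown [HB], Ellenberg–Venkatesh [EV] and Salberger [S], Walsh [W] proved $N(C,B)\ll_{d,n}B^{2/d}$. To my knowledge, the best subsequent bounds are

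$$N(C,B)\ll_n d^4B^{2/d},\tag{1}$$

due to Castryck, Cluckers, Dittmann and Nguyen [CCDN, Theorem 2], and

$$N(C,B)\ll_n d^2B^{2/d}(\log 2B)^{12},\tag{2}$$

due to Binyamini, Cluckers and Kato [BCK, Theorem 1], following [BCN].

Walsh deduced his bound from a theorem on primitive irreducible forms $f\in\mathbb Z[x_0,\dots,x_{n+1}]$ of degree $d$. Let $\|f\|$ be the largest absolute value of a coefficient, and put

$$W=B^{(n+1)/(nd^{1/n})}\,\|f\|^{-1/(nd^{1+1/n})}.$$

Then the zeros of $f$ of height at most $B$ are zeros of a form not divisible by $f$, of degree

$$\ll_{d,n}W\,(1+\log\|f\|)+\log 2B.\tag{3}$$

See [W, Theorem 1.3] and [CCDN, §3.1]. We quote the additive term from [CCDN]. The preprint [W] states it as $O_d(1)$, which makes a difference only when $W<1$.

The factor $\log\|f\|$ comes from primes of bad reduction. It is also the source of the logarithm in the bound $\ll d^3B^{1/d}(\log B+d)$ for integer points on affine plane curves [CCDN, Theorem 3], which is the best general bound I know for fixed $d$.

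### New results

**Theorem 1.** *There is an absolute constant $c$, and for each $d$ a constant $c_d$, such that every integral curve of degree $d$ in any $\mathbb P^n_{\mathbb Q}$ satisfies*

$$N(C,B)\le c\,d\,B^{2/d}+c_d\qquad(B\ge1).$$

*Conversely, the projective closure of $y=\binom xd$ has $N(C,B)\ge c^{-1}dB^{2/d}$ for all $B\ge15^d$.*

Thus $\sup_C N(C,B)\asymp dB^{2/d}$, with absolute constants, once $B\ge B_0(d)$. The next theorem contains (1) and improves (2), for all $d$ and $B$.

**Theorem 2.** *Every integral curve $C\subset\mathbb P^n_{\mathbb Q}$ of degree $d$ satisfies*

$$N(C,B)\ll_n d^2B^{2/d}\min\{d,\log 2B\}^2.$$

For the third result, let $B_0,\dots,B_{n+1}\ge1$ and $f=\sum c_ex^e$. Put

$$V=\prod B_i,\qquad |f|_{\mathbf B}=\max_e|c_e|\mathbf B^e,\qquad W=\big(V^d/|f|_{\mathbf B}\big)^{1/(nd^{1+1/n})}.$$

When all $B_i=B$, this is the previous $W$.

**Theorem 3.** *Let $n\ge1$, and let $f\in\mathbb Z[x_0,\dots,x_{n+1}]$ be a primitive irreducible form of degree $d$. There is an integer form, not divisible by $f$ and of degree*

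$$\ll_{d,n}W+\log 2V,$$

*which vanishes at every integer zero of $f$ with $|x_i|\le B_i$ for all $i$.*

**Corollary 4.**

(a) *If $C\subset\mathbb P^2$ is defined by a primitive irreducible form $f$ of degree $d$, then*
$$N(C,B)\ll_d B^{2/d}\|f\|^{-1/d^2}+\log 2B.$$

(b) *An irreducible polynomial in $\mathbb Q[x,y]$ of degree $d$ has $O_d(B^{1/d})$ integer zeros with $|x|,|y|\le B$.*

Both parts follow from Theorem 3 and Bézout's theorem. For (b), homogenize and use the box $(1,B,B)$. Then $V=B^2$ and $|f|_{\mathbf B}\ge B^d$, so $W\le B^{1/d}$ (compare [EV, Remark 2.3]). The curve $y=x^d$ shows that (b) is sharp.

**What is not proved.** Our constant $c_d$ is not explicit. The examples in [CCDN] with $N(C,B)\ge d^2B^{2/d}/5$ force $c_d\gg d^2$ for large $d$. We do not settle whether $N(C,B)\ll d^2B^{2/d}$ holds for every $d$ and $B$.

## 2. Reduction to plane curves

This is a standard projection argument (compare [CCDN]), with constants independent of $n$.

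**Lemma 5.** *Let $C\subset\mathbb P^n_{\mathbb Q}$ be an integral curve of degree $d$. Either $\#C(\mathbb Q)\le d^2$, or there is a geometrically integral plane curve $C'/\mathbb Q$ of degree $d$ with*
$$N(C,B)\le N(C',c'd^3B)+d^2$$
*for all $B$, where $c'$ is absolute.*

*Proof.* If $C$ is not geometrically integral, its rational points lie on two distinct conjugate components, so there are at most $d^2$ of them.

Otherwise its linear span has dimension $r\le d$. Some $r+1$ of the coordinates map the span isomorphically to $\mathbb P^r$ without increasing heights. So we may assume $3\le n\le d$.

The dual variety of $C$ has degree $O(d^2)$, and $C$ has $O(d^2)$ singular points. Hence the hyperplanes that do not meet $C$ in exactly $d$ distinct points lie in a hypersurface of degree $O(d^2)$. A nonzero polynomial of degree $D$ is nonzero at some integer point with coordinates in $[0,D]$. We can therefore choose successively integer linear forms $\ell_0,\ell_1,\ell_2$, with coefficients $O(d^2)$, such that:

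- $\ell_0$ cuts out $d$ distinct points of $C$;
- $\ell_1$ vanishes at none of them;
- $\ell_2/\ell_1$ separates them.

The image $C'$ of the morphism $(\ell_0:\ell_1:\ell_2)$ meets a line in $d$ distinct points. So it has degree $d$, and the map is birational. A point of multiplicity $\mu$ on $C'$ has at most $\mu$ preimages, and $\sum(\mu-1)\le d^2$. Heights grow by a factor $O(d^3)$. ∎

Note that $(c'd^3)^{2/d}$ is bounded by an absolute constant.

## 3. Proof of Theorem 3

We use Salberger's global determinant method [S], with the gain from the height of $f$ found in [EV] and [W]. The new ingredient is Proposition 7. It shows that a prime which fails to give its expected contribution gives a much larger one after the points are split into at most $d$ classes. Splitting at boundedly many such primes then compensates for all the others.

In this section implied constants, and the word "bounded", depend only on $d$ and $n$. A *zero* is a primitive integer vector at which $f$ vanishes. It suffices to treat these.

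Let $\mathcal P_M$ be the lattice of integer forms of degree $M$, of rank $r_M=\binom{M+n+1}{n+1}$. For $M\ge d$, Gauss's lemma shows that $R_M=\mathcal P_M/f\mathcal P_{M-d}$ is free, of rank

$$s=dM^n/n!+O(M^{n-1}).$$

For a basis $g_1,\dots,g_s$ of $R_M$ and zeros $P_1,\dots,P_s$, put $\Delta=\det(g_i(P_j))\in\mathbb Z$. Set

$$\alpha=\frac{n\,d^{1+1/n}}{(n+1)!}.$$

### 3.1 The size of the determinant

**Lemma 6.** *If $M\ge\max(d,\log 2V)$ and the $P_j$ lie in the box, then*

$$\log|\Delta|\le\alpha M^{n+1}\big(\log(1+W)+O(1)\big).$$

*Proof.* Declare the monomials $x^e/\mathbf B^e$ orthonormal. Then $\mathcal P_M$ has covolume $V^{\sigma_M}$, where $\sigma_M=\binom{M+n+1}{n+2}$.

Put $\tilde f(y)=f(B_0y_0,\dots,B_{n+1}y_{n+1})$, and order the monomials of degree $M-d$ lexicographically. The distance from $fx^e$ to the span of the earlier $fx^{e'}$ equals $\mathbf B^e\|\tilde fh\|_2$, for some real form $h$ with leading term $y^e$.

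The Mahler measure $\mathfrak m$ is multiplicative and at most the $\ell^2$-norm. Also $\mathfrak m(h)\ge1$ and $\mathfrak m(\tilde f)\gg|f|_{\mathbf B}$. Hence this distance is $\gg\mathbf B^e|f|_{\mathbf B}$. By Gram–Schmidt, the covolume of $R_M$ in the quotient norm satisfies

$$\log\operatorname{covol}R_M\le(\sigma_M-\sigma_{M-d})\log V-r_{M-d}\log|f|_{\mathbf B}+O(M^{n+1}).$$

We have $\sigma_M-\sigma_{M-d}=r_{M-1}+\dots+r_{M-d}=d\,r_{M-d}+O(M^n)$. Evaluation at $P_j$ has norm at most $\sqrt{r_M}$. Hadamard's inequality and $\log V\le M$ give

$$\log|\Delta|\le r_{M-d}\log(V^d/|f|_{\mathbf B})+O(M^{n+1}).$$

Finally, use $r_{M-d}=M^{n+1}/(n+1)!+O(M^n)$ and
$$\log(V^d/|f|_{\mathbf B})\le nd^{1+1/n}\log(1+W)\ll M.\qquad∎$$

### 3.2 A dichotomy at every prime

**Proposition 7.** *There are $p_0,M_0,\beta>0$, depending only on $d$ and $n$, such that every prime $p>p_0$ has at least one of the following properties.*

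**(G)** *For all $M\ge M_0$ and all zeros $P_1,\dots,P_s$,*
$$v_p(\Delta)\ge\alpha M^{n+1}\big(p^{-1}-O(p^{-3/2})\big)-O(M^n).$$

**(S)** *The zeros can be partitioned into at most $d$ classes so that $v_p(\Delta)\ge\beta M^{n+1}$ whenever $M\ge M_0$ and all the $P_j$ lie in one class.*

*Proof.* Take $p_0\ge d^2$ and work over $\mathbb Z_p$. The number $v_p(\Delta)$ is unchanged by a change of basis of $R_M\otimes\mathbb Z_p$, by a coordinate change in $GL_{n+2}(\mathbb Z_p)$, or by scaling the points by units.

Since $p>d$, the reduction of $f$ is nonzero at some $\mathbb F_p$-point. So we may assume that $f$ is monic of degree $d$ in $y=x_{n+1}$. From now on write

$$x=(x_0,\dots,x_n),\qquad A=\mathbb Z_p[x],\qquad R=A[y]/(f),$$

and let $R_M$ denote the degree $M$ part of $R$.

Extend the $p$-adic Gauss valuation $v$ of $K=\operatorname{Frac}A$ to $\overline K$. Bars on elements denote residues. The form $f$ is squarefree over $\mathbb Q_p$, so it has distinct roots $y_1,\dots,y_d\in\overline K$. For $u\in R[1/p]$ put

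$$u_i=u(x,y_i),\qquad v(u)=\min_iv(u_i),\qquad F_u(x,Z)=\prod_i(Z-u_i)\in A[1/p][Z].$$

If $u\ne0$, then $v(u)$ is a rational number with denominator at most $d$. Call $u$ *integral* if $v(u)\ge0$. Elements of $R$ are integral.

If $u$ is integral, then $F_u\in A[Z]$. Since $F_u(x,u)=0$, it follows that $u(P)\in\mathbb Z_p$ for every zero $P$.

**Step 1: witnesses.** Call $w\in R[1/p]$ a *witness* for a set $\Sigma$ of zeros if:

- $w$ is homogeneous of bounded degree $e\ge1$;
- $v(w)=0$;
- $w(P)\in p\mathbb Z_p$ for all $P\in\Sigma$.

We claim that if $\Sigma$ has a witness, then $v_p(\Delta)\gg M^{n+1}$ for points of $\Sigma$ and $M\ge\max(d,2e)$.

The integral elements of degree $M$ form the unit ball of a norm on $R_M[1/p]$. They therefore form a lattice $\widetilde R_M\supset R_M$. It suffices to prove the bound for the determinant formed with a basis of $\widetilde R_M$. Its entries lie in $\mathbb Z_p$.

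Put $j=\lfloor M/2e\rfloor$. For $a\in A\setminus pA$ we have $v(w^ja)=0$. Thus the elements $w^jx^\gamma$ with $|\gamma|=M-je$ are independent in $\widetilde R_M/p\widetilde R_M$, and they extend to a basis. There are $\gg M^n$ of them, and their values on $\Sigma$ are divisible by $p^j$. This proves the claim.

So (S) holds whenever the zeros are covered by at most $d$ sets with witnesses.

**Step 2: separating the roots.** We show that either (S) holds, or there is a homogeneous integral $u$ of bounded positive degree with $\bar u_1,\dots,\bar u_d$ distinct. The construction is in the spirit of MacLane's key polynomials.

Start with $u=y$. Suppose $u$ has degree $e$ and the $\bar u_i$ take exactly $r<d$ values. Consider the conditions

$$\sum_iw_iu_i^j=0\qquad(0\le j<r)\tag{4}$$

on $w\in R_D[1/p]$. The $j$th sum is a form in $x$ of degree $D+je$. So (4) imposes at most $rD^n/n!+O_e(D^{n-1})$ linear conditions on a space of dimension $dD^n/n!+O(D^{n-1})$. For some bounded $D\ge d$ there is a solution $w\ne0$.

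Suppose $v(w)=a/m$ in lowest terms, with $m>1$. Then $w'=w^m/p^a$ has $v(w')=0$. At a zero $P$, the number $v_p(w'(P))=m\,v_p(w(P))-a$ is nonnegative and cannot be $0$. So $w'$ is a witness for all zeros, and (S) holds.

Otherwise, scale $w$ so that $v(w)=0$. Suppose $\bar w_i$ depended only on $\bar u_i$. Then the reduction of (4) would be a Vandermonde system whose multiplicities are at most $d<p$. This would force all $\bar w_i=0$, contradicting $v(w)=0$.

So the pairs $(\bar u_i,\bar w_i)$ take more than $r$ values. Since $p>d^2$, there is an integer $c$ such that $x_0^Du+c\,x_0^ew$ has more than $r$ distinct residues. Replace $u$ by this element. The process stops after fewer than $d$ steps, so all degrees stay bounded.

**Step 3: the reducible cases.** Let $u$ be as in Step 2, and put $F=F_u$. Its reduction $\bar F\in\mathbb F_p[x,Z]$ is weighted homogeneous of bounded degree, and it is monic and separable in $Z$.

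Suppose $\bar F$ is reducible over $\mathbb F_p$. Lift its monic irreducible factors to weighted homogeneous polynomials $F^{(j)}$. Each has degree less than $d$ in $Z$, so $v(F^{(j)}(x,u))=0$. At every zero, some $F^{(j)}(x,u)$ is divisible by $p$. This gives at most $d$ witnesses, and (S) holds.

Suppose $\bar F$ is irreducible but not absolutely irreducible. Each of its $\mathbb F_p$-points lies on at least two conjugate components, so is singular. Hence $\partial_ZF(x,u)$, whose residues are $\prod_{j\ne i}(\bar u_i-\bar u_j)\ne0$, is a witness for all zeros.

**Step 4: $\bar F$ absolutely irreducible.** We prove (G), adapting the argument of [HB] and [S].

The discriminant $\delta\in A$ of $F$ in $Z$ is a form of bounded degree with $\bar\delta\ne0$. For $g\in R$, the traces $\operatorname{Tr}(gu^i)$ lie in $A$, and $\det(\operatorname{Tr}u^{i+j})_{0\le i,j<d}=\delta$. Cramer's rule gives

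$$\delta R\subset A[u].\tag{5}$$

For a zero $P$, the vector $x(P)$ is nonzero modulo $p$, since $f$ is monic in $y$. Scale $P$ so that the first unit coordinate of $x(P)$ is $1$. Write $x(P)=a+\tau(P)$, where $a$ is a fixed normalized lift of $\overline{x(P)}$. Omitting the normalized coordinate, we have $\tau(P)\in p\mathbb Z_p^n$. Group the zeros into cells of two kinds.

- If $\bar\delta(\bar a)\ne0$, a cell consists of the zeros with given $\overline{x(P)}$ and $\overline{u(P)}$. By Hensel's lemma, $u$ is given on the cell by a series in $\mathbb Z_p[[\tau]]$. By (5), so is every $g\in R$. The Lang–Weil estimate [LW] gives $p^{n+1}+O(p^{n+1/2})$ points on the affine hypersurface $\bar F=0$. Dividing by the action of $\mathbb F_p^\times$, there are at most $p^n+O(p^{n-1/2})$ such cells.
- If $\bar\delta(\bar a)=0$, a cell consists of the zeros with given $\overline{x(P)}$. On it, every $g\in R$ is a combination of $1,y,\dots,y^{d-1}$ with coefficients in $\mathbb Z_p[\tau]$. There are $O(p^{n-1})$ such cells.

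Thus there are $\mu\le p^n+O(p^{n-1/2})$ functions $\epsilon_l$ on the zeros, with values in $\mathbb Z_p$, such that each $g\in R_M$ is a convergent $\mathbb Z_p$-combination of the functions $\epsilon_l\tau^\gamma$.

Expand $\Delta$ by multilinearity. A nonzero term involves $s$ distinct pairs $(l,\gamma)$. If $k_i$ is the $i$th smallest of their degrees $|\gamma|$, then $i\le\mu(k_i+n)^n/n!$. Therefore

$$v_p(\Delta)\ge\sum_{i=1}^s\Big(\big(n!\,i/\mu\big)^{1/n}-n\Big)\ge\frac n{n+1}\Big(\frac{n!}{\mu}\Big)^{1/n}s^{1+1/n}-ns.$$

Substituting the estimates for $s$ and $\mu$ gives (G). ∎

### 3.3 Conclusion

Put $k=\lceil\alpha/\beta\rceil$ and $M=\lceil\Lambda(1+W+\log2V)\rceil$, with $\Lambda$ large in terms of $d$ and $n$. Call a prime in $(p_0,M]$ *bad* if (G) fails for it.

If there are at least $k$ bad primes, take the $k$ largest, and let $q$ be the least of these. Intersect their partitions from (S), obtaining at most $d^k$ classes. If there are fewer than $k$ bad primes, put $q=p_0$ and use a single class.

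Suppose that $\Delta\ne0$ for some zeros in the box belonging to one class. All but at most $k$ primes in $(q,M]$ satisfy (G). By the estimates of Mertens and Chebyshev, these primes contribute at least

$$\alpha M^{n+1}\big(\log(M/q)-O(1)\big)$$

to $\log|\Delta|$. In the first case, the $k$ chosen bad primes contribute at least a further $k\beta M^{n+1}\log q\ge\alpha M^{n+1}\log q$. In the second case, $\log q=O(1)$. In both cases,

$$\log|\Delta|\ge\alpha M^{n+1}(\log M-O(1)).$$

For large $\Lambda$ this contradicts Lemma 6.

So, for each class, some nonzero element of $R_M$ vanishes at all its zeros in the box. The product of lifts of these elements has degree at most $d^kM$ and is not divisible by the irreducible form $f$. ∎

## 4. Proof of Theorem 1

The main step is a bound, linear in $d$, for the leading constant in the point count on a rational curve. Implied constants without subscripts are now absolute.

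**Proposition 8.** *Let $F,G\in\mathbb Z[X,Y]$ be forms of degree $d$ with nonzero resultant. Then, as $B\to\infty$,*

$$\#\{t\in\mathbb P^1(\mathbb Q):H(F(t):G(t))\le B\}\sim c_{F,G}B^{2/d},\qquad\text{with}\quad c_{F,G}\ll d.$$

The asymptotic formula itself is known; see for example [O]. We recall why it holds. For primitive $x\in\mathbb Z^2$, the number $\gcd(F(x),G(x))$ divides $\operatorname{Res}=\operatorname{Res}(F,G)$, so it depends only on $x$ modulo $\operatorname{Res}$. Counting primitive vectors in each residue class gives $c_{F,G}=\frac12\omega_\infty\prod_p\omega_p$, where

$$\omega_\infty=\operatorname{area}\{x\in\mathbb R^2:|F(x)|,|G(x)|\le1\},\qquad \omega_p=\int_{\mathbb Z_p^2\setminus p\mathbb Z_p^2}\max(|F|_p,|G|_p)^{-2/d}dx.$$

Put $\omega_v^*=|\operatorname{Res}|_v^{1/d^2}\omega_v$. By the product formula, $c_{F,G}=\frac12\prod_v\omega_v^*$. The bound $c_{F,G}\ll d$ now follows from Mertens's estimate and the next two lemmas.

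**Lemma 9.** $\omega_\infty^*\le2\pi$.

*Proof.* Put $z=X+iY$ and $Q=F+iG$. The form $Q$ has no nontrivial real zero. So it is a constant $c$ times a product of $d$ factors, the $j$th being $z-a_j\bar z$ or its conjugate, with $|a_j|<1$.

The determinant of the $j$th factor of $Q$ and the $k$th factor of $\bar Q$ has absolute value $2|1-a_j\bar a_k|$ or $2|a_j-a_k|$. The second is at most the first. With $\Pi=\prod_{j,k}|1-a_j\bar a_k|$, this gives

$$2^d|\operatorname{Res}|=|\operatorname{Res}(Q,\bar Q)|\le|c|^{2d}\,2^{d^2}\,\Pi.$$

The region defining $\omega_\infty$ lies in $\{|Q|\le\sqrt2\}$. In polar coordinates,

$$\omega_\infty\le2^{1/d}\pi|c|^{-2/d}\int_0^{2\pi}\prod_j|1-a_je^{i\theta}|^{-2/d}\,\frac{d\theta}{2\pi}.$$

The first Lebedev–Milin inequality [D, §5.1] states that, for $\varphi=\sum_{m\ge1}\varphi_m\zeta^m$ holomorphic near the closed unit disc, the mean of $|e^\varphi|^2$ on the circle is at most $\exp\sum m|\varphi_m|^2$.

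Take $\varphi=-d^{-1}\sum_j\log(1-a_j\zeta)$. Then $\sum m|\varphi_m|^2=-d^{-2}\log\Pi$, so the integral is at most $\Pi^{-1/d^2}$. Combining the two displays proves the lemma. ∎

**Lemma 10.** *For every prime $p$,*
$$\log\omega_p^*\le\frac{\log p}p+O\Big(\frac{\log p}{p^{3/2}}\Big).$$
*There is an absolute $p_1$ such that $\omega_p^*\le1$ for $p\ge\max(3d,p_1)$.*

*Proof.* **Normalization.** Scaling $(F,G)$ by an element of $\mathbb Q_p^\times$ does not change $\omega^*_p$.

The measure defining $\omega_p$ is invariant under $x\mapsto px$, and we integrate over a fundamental domain for this action. So a substitution $\gamma\in GL_2(\mathbb Q_p)$ multiplies $\omega_p$ by $|\det\gamma|_p^{-1}$. It multiplies the resultant by $(\det\gamma)^{d^2}$, and hence also preserves $\omega_p^*$.

We may thus assume that $F,G\in\mathbb Z_p[X,Y]$, and that $v(\operatorname{Res})$ is minimal among integral pairs obtained by these operations. Here $v=v_p$.

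Choose $\lambda\in\overline{\mathbb Z}_p$ with residue outside $\mathbb F_p$. Then $v(a+\lambda b)=\min(v(a),v(b))$ for $a,b\in\mathbb Q_p$, and likewise for $\lambda+1$. Factor

$$F+\lambda G=\prod_{i=1}^d\ell_i,\qquad F+(\lambda+1)G=\prod_{j=1}^d\ell'_j$$

into primitive linear forms over $\overline{\mathbb Z}_p$. Then $\operatorname{Res}=\pm\prod_{i,j}\det(\ell_i,\ell_j')$.

**Weights on discs.** A *disc of level $k\ge1$* is a fibre of $\mathbb P^1(\mathbb Z_p)\to\mathbb P^1(\mathbb Z/p^k)$. It contains $p$ discs of level $k+1$, its *children*. For a primitive linear form $\ell$ and a primitive $x$ in a disc $D$ of level $k$, put

$$t_D(\ell)=\min(v(\ell(x)),k)-\min(v(\ell(x)),k-1)\in[0,1].$$

This is independent of $x\in D$, and $v(\ell(x))=\sum_{D\ni x}t_D(\ell)$. At each level at most one disc has $t_D(\ell)>0$, and all larger discs containing it have $t=1$.

For non-proportional $\ell,\ell'$, take $x$ in the smallest disc on which both weights are positive, if there is one. This gives

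$$\sum_Dt_D(\ell)t_D(\ell')\le\min\big(v(\ell(x)),v(\ell'(x))\big)\le v(\det(\ell,\ell')).$$

Put $a_D=d^{-1}\sum_it_D(\ell_i)$. Complete $x\in D$ to a basis $x,x'$ of $\mathbb Z_p^2$. By Gauss's lemma, $\sum_i\min(v(\ell_i(x)),k)$ is the least valuation of a coefficient of the pair $(F,G)(Xx+p^kYx')$. Hence $da_D$ is an integer, and the $\ell'_j$ give the same value of $a_D$. We obtain

$$\min(v(F(x)),v(G(x)))=d\sum_{D\ni x}a_D,\qquad \sum_{D'\text{ child of }D}a_{D'}\le a_D,\qquad \sum_Da_D^2\le\frac{v(\operatorname{Res})}{d^2}.\tag{6}$$

The last inequality is a form of Max Noether's intersection inequality. It shows that only finitely many $a_D$ are nonzero.

If $D$ has level 1, the substitution above followed by division by $p^{da_D}$ changes $v(\operatorname{Res})$ by $d^2(1-2a_D)$. By minimality, $a_D\le\frac12$. By (6), this bound holds at all levels.

**Deeper levels.** Put $\theta(a)=p^{2a-a^2}$. On $[0,\frac12]$ this function is increasing and at most $p^{3/4}$, and $\theta(a)-1\le2a\theta(a)\log p$.

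Let $Y_D$ be the mean over $x\in D$ of $\prod_{x\in D'\subsetneq D}\theta(a_{D'})$. We claim that

$$Y_D\le1+13\,a_D\,\theta(a_D)\,\frac{\log p}p.\tag{7}$$

This is clear if $a_D=0$. If it holds for a child $D'$ of weight $a'$, then

$$\theta(a')Y_{D'}-1\le(2+13p^{-1/4})\,a'\theta(a')\log p\le13\,a'\theta(a')\log p.$$

Now $Y_D$ is the mean of $\theta(a_{D'})Y_{D'}$ over the $p$ children. So (7) follows from (6) by downward induction on the level.

**The first level.** By (6), with sums over the $p+1$ discs of level 1,

$$\omega_p^*\le p^{-\sum a_D^2}\cdot\frac1{p+1}\sum p^{2a_D}Y_D.$$

Using $\log t\le t-1$ and (7), we get $\log\omega_p^*\le\sum\Phi(a_D)$, where

$$\Phi(a)=\frac{p^{2a}-1}p+13a\,p^{4a-a^2-2}\log p-a^2\log p.$$

For bounded $p$ this gives $\log\omega_p^*\le O(1)$, which suffices. Let $p$ be large.

On $[\frac18,\frac12]$ we have $\Phi\le O(1)-\frac1{64}\log p<0$. On $[0,\frac18]$, the inequality $e^y-1\le y+\frac12y^2e^y$ gives

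$$\Phi(a)\le\Big((2+\eta)\frac ap-(1-\eta)a^2\Big)\log p,\qquad\eta=13p^{-1/2}\le\tfrac14.$$

The right side is at most $(1+O(\eta))p^{-2}\log p$. Summing over the $p+1$ discs proves the first assertion.

If $p\ge3d$, the right side is nonpositive for $a=0$ and for $a\ge1/d$. Since $da_D\in\mathbb Z$, the second assertion follows. ∎

### The upper bound in Theorem 1

By Lemma 5, we may assume that $C$ is a geometrically integral plane curve, with primitive equation $f$. If $\|f\|$ exceeds a suitable constant depending on $d$, Corollary 4(a) gives

$$N(C,B)\le B^{2/d}+O_d(\log2B)\le2B^{2/d}+O_d(1).$$

Only finitely many curves of degree $d$ remain. It therefore suffices to show, for each fixed $C$, that

$$\limsup_{B\to\infty}B^{-2/d}N(C,B)\ll d.$$

All but finitely many rational points of $C$ lift to its normalization. If the genus is positive, the limit is $0$, by the Mordell–Weil theorem and Néron–Tate heights in genus one, and by Faltings's theorem in higher genus. It is also $0$ if the normalization has no rational point.

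Otherwise $C$ is parametrized birationally by integer binary forms $(\phi_0:\phi_1:\phi_2)$ of degree $d$ without a common zero, where we may assume $\phi_0\ne0$. For some $a\in\{0,\dots,d\}$, the forms $F=\phi_0$ and $G=\phi_1+a\phi_2$ have no common zero. Then $H(F(t):G(t))\le(d+1)H(\phi(t))$. Since $(d+1)^{2/d}\le4$, Proposition 8 finishes the proof. ∎

### The lower bound in Theorem 1

Let $x=a/b\in(0,d]$ be in lowest terms. Then $|\binom xd|\le1$, and $\binom xd\in\mathbb Z_p$ for $p\nmid b$. Put $\rho(b)=\prod_{p\mid b}p^{1/(p-1)}$. Since $v_p(d!)\le d/(p-1)$, the point $(1:x:\binom xd)$ has height at most

$$d\,(b\rho(b))^d\le(2b\rho(b))^d.$$

Let $X=\lfloor B^{1/d}/15\rfloor\ge1$. The mean of $\log\rho(b)$ over $b\le X$ is at most $\sum_p\frac{\log p}{p(p-1)}<1$. So at least half of these $b$ have $\rho(b)\le e^2$.

Each such $b$ gives $d\varphi(b)\ge db/\rho(b)\ge db/e^2$ points of height at most $B$, where $\varphi$ is Euler's function. The total is $\gg dX^2\gg dB^{2/d}$. ∎

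## 5. Proof of Theorem 2

We may assume $N(C,B)>d^2$. Then $d^2\le(3B)^{n+1}$, so $\log d\ll_n\log2B$. By Lemma 5, it suffices to treat a geometrically integral plane curve, with absolute constants.

Put

$$b=\log3B,\qquad k=\lceil\Lambda b\rceil,\qquad m=\binom{k+2}2,$$

where $\Lambda$ is a large absolute constant. If $d\le k$, the theorem follows from (1). So assume $k<d$.

Let $S$ be the set of points of $C(\mathbb Q)$ of height at most $B$ with $x_0\ne0$. This omits at most $d$ points. Put $N=\#S$. It suffices to prove $N\le32md^2$, so suppose that

$$N>32md^2.$$

We shall find more than $d^2$ points of $S$ on which, for every $j$, a polynomial can be made smaller by a factor $e^{-j}$ using only $O(jd/k)$ linear conditions. A determinant argument will then put these points on a curve of degree $d-1$.

Let $X$ be the normalization of the affine curve $C(\mathbb C)\cap\{x_0\ne0\}$. Lift each point of $S$ to one point of $X$. The map $w=(1,x_1/x_0,x_2/x_0):X\to\mathbb C^3$ is holomorphic and proper. In the Euclidean norm, $|w|\ge1$ on $X$ and $|w|\le e^b$ on $S$.

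**Step 1: isotropic position.** This step is Forster's theorem [F], whose short proof we include. Balanced embeddings are used in a related way for eigenvalue bounds in [BLY].

Let $U_0:X\to\mathbb C^m$ be the vector of monomials of degree $k$ in $w$. Since $k<d$, Bézout's theorem shows that a hyperplane contains $U_0(x)$ for at most $dk$ points $x\in S$. By compactness there is $\epsilon>0$ such that every unit linear form has absolute value at least $\epsilon$ on all but at most $dk$ of these vectors.

Let $A\in SL_m(\mathbb C)$ have operator norm $\sigma$. Then $|AU_0(x)|\ge\epsilon\sigma$ for all but at most $dk$ points of $S$, and $|AU_0(x)|\ge\sigma^{1-m}$ for all of them. Since $N>mdk$, the sum $\sum_{x\in S}\log|AU_0(x)|$ tends to infinity with $\sigma$. It therefore attains a minimum at some $A$.

Put $U=AU_0$ and $u=U/|U|$. Differentiating at the minimum in traceless Hermitian directions gives $\sum_{x\in S}u(x)u(x)^*=(N/m)I$. With $\kappa(x,y)=|\langle u(y),u(x)\rangle|^2\le1$, this says

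$$\sum_{x\in S}\kappa(x,y)=N/m\qquad\text{for every }y\in X.\tag{8}$$

**Step 2: many close pairs.** The Hermitian matrix $(\langle u(y),u(x)\rangle^2)_{x,y\in S}$ has trace $N$. As a function of $y$, each entry is a form of degree $2k$ in $w(y)$ divided by $|U(y)|^2$. So the rank is at most $\binom{2k+2}2\le4m$. Cauchy–Schwarz applied to the eigenvalues gives

$$\sum_{x,y\in S}\kappa(x,y)^2\ge N^2/(4m).$$

Call $(x,y)\in S^2$ *close* if $\kappa(x,y)\ge\frac18$. By (8), the other pairs contribute at most $N^2/(8m)$ to this sum. Hence there are at least $N^2/(8m)$ close pairs.

**Step 3: a random divisor.** Let $c_0=2\,\mathbb E\big|\log|\gamma|\big|$, where $\gamma$ is a standard complex Gaussian. For $x\in S$ define

$$\psi_x(y)=L+\tfrac12\log\kappa(x,y)-b^{-1}\log|w(y)|,\qquad\Omega_x=\{y\in X:\psi_x(y)>0\}.$$

By Sard's theorem, we can choose $L\in[4c_0+4,4c_0+5]$ so that $0$ is a regular value of every $\psi_x$. On $\overline{\Omega}_x$ we have

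$$|w|\le e^{Lb},\qquad\kappa(x,\cdot)\ge e^{-2L}.\tag{9}$$

So $\Omega_x$ is relatively compact with smooth boundary. For a close pair, $\psi_x(y)\ge L-3>0$.

Let $G_x\ge0$ be the Green function of $\Omega_x$, taken to be zero between different components. Let $\nu_y$ be the harmonic measure on $\partial\Omega_x$ seen from $y$. For a nonzero holomorphic function $h$ on $X$, the Poisson–Jensen formula reads

$$\log|h(y)|=\int\log|h|\,d\nu_y-\sum_{z\in\Omega_x}\operatorname{ord}_z(h)\,G_x(y,z).\tag{10}$$

Let $\ell$ and $\ell'$ be standard complex Gaussian linear forms on $\mathbb C^m$ and $\mathbb C^3$. Let $Z$ be the zero divisor of $\ell(U)\,\ell'(w)$ on $X$. Almost surely it avoids $S$ and has degree at most $d(k+1)$. Let $Z_x$ be its restriction to $\Omega_x$, and put

$$\Gamma_x(y)=\sum_{z\in Z_x}G_x(y,z),$$

with multiplicities.

The function $\xi=\log|\ell(u)|+b^{-1}\log|\ell'(w/|w|)|$ satisfies $\mathbb E|\xi(y)|\le c_0$ for every $y\in X$. Moreover,

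$$\xi-\psi_x=\log|\ell(U)|+b^{-1}\log|\ell'(w)|-\log|\langle U,u(x)\rangle|-L.$$

Apply (10) to the three holomorphic functions on the right. The third has no zero in $\overline\Omega_x$, by (9). Since $b\ge1$ and $\psi_x=0$ on the boundary, we obtain

$$\Gamma_x(y)\ge\psi_x(y)+\int\xi\,d\nu_y-\xi(y).$$

By Markov's inequality, $|\int\xi\,d\nu_y-\xi(y)|\le4c_0$ with probability at least $\frac12$.

Call a close pair *good* if $\Gamma_x(y)\ge1$. We have shown that each close pair is good with probability at least $\frac12$. Fix $\ell,\ell'$ giving at least $N^2/(16m)$ good pairs.

**Step 4: choosing a centre.** Let $S_x$ be the set of $y$ for which $(x,y)$ is good. By (8) and the symmetry of $\kappa$, we have $\#S_x\le8N/m$. Since $\sum_x\#S_x\ge N^2/(16m)$, at least $N/256$ points $x$ have $\#S_x\ge N/(32m)$.

By (8) and (9), each point of $X$ lies in at most $e^{2L}N/m$ of the domains $\Omega_x$. Hence

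$$\sum_{x\in S}\deg Z_x\le e^{2L}d(k+1)N/m.$$

We can therefore fix $x$ with

$$\#S_x\ge\frac N{32m}>d^2,\qquad 1\le\mu:=\deg Z_x\le\frac{512\,e^{2L}d}{k}.\tag{11}$$

**Step 5: the determinant.** By (11) and Bézout's theorem, no nonzero form of degree $d-1$ vanishes on $S_x$. Put $s=d(d+1)/2$. There are then $y_1,\dots,y_s\in S_x$ such that the determinant $\Delta$ of the monomials of degree $d-1$ at the vectors $w(y_j)$ is nonzero. Clearing denominators gives

$$|\Delta|\ge e^{-bds}.$$

Give the complex forms of degree $d-1$ the $\ell^2$-norm on coefficients. Requiring $g(w)$ to vanish on the divisor $jZ_x$ imposes at most $j\mu$ linear conditions on $g$. So there is an orthonormal basis $g_1,\dots,g_s$, chosen in reverse order, in which $g_i(w)$ vanishes on $j_iZ_x$, where $j_i=\lfloor(i-1)/\mu\rfloor$.

By (9), $|g_i(w)|\le|w|^{d-1}\le e^{Lbd}$ on $\overline\Omega_x$. Formula (10) and $\Gamma_x\ge1$ on $S_x$ now give

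$$|g_i(w(y))|\le e^{Lbd-j_i}\qquad(y\in S_x).$$

A unitary change of basis preserves $|\Delta|$. Hence

$$-bds\le\log|\Delta|\le s\log s+Lbds-\frac{s(s-1)}{2\mu}+s.$$

It follows that $d^2/\mu\ll bd$. With (11), this gives $k\ll b$, with an absolute constant independent of $\Lambda$. For large $\Lambda$ this contradicts $k\ge\Lambda b$.

Thus $N\le32md^2\ll d^2(\log2B)^2$, which proves Theorem 2. ∎

## References

[BCK] G. Binyamini, R. Cluckers, F. Kato, *Sharp bounds for the number of rational points on algebraic curves and dimension growth, over all global fields*, Proc. Lond. Math. Soc. 130 (2025), e70016.

[BCN] G. Binyamini, R. Cluckers, D. Novikov, *Bounds for rational points on algebraic curves, optimal in the degree, and dimension growth*, arXiv:2302.04209.

[BLY] J.-P. Bourguignon, P. Li, S.-T. Yau, *Upper bound for the first eigenvalue of algebraic submanifolds*, Comment. Math. Helv. 69 (1994).

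[BP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).

[CCDN] W. Castryck, R. Cluckers, P. Dittmann, K. H. Nguyen, *The dimension growth conjecture, polynomial in the degree and without logarithmic factors*, Algebra Number Theory 14 (2020), 2261–2294; arXiv:1904.13109.

[D] P. Duren, *Univalent Functions*, Springer, 1983.

[EV] J. Ellenberg, A. Venkatesh, *On uniform bounds for rational points on nonrational curves*, Int. Math. Res. Not. (2005).

[F] J. Forster, *A linear lower bound on the unbounded error probabilistic communication complexity*, J. Comput. System Sci. 65 (2002).

[HB] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).

[LW] S. Lang, A. Weil, *Number of points of varieties in finite fields*, Amer. J. Math. 76 (1954).

[O] M. Olechnowicz, *Heights and morphisms in number fields*, arXiv:2411.13522.

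[S] P. Salberger, *Counting rational points on projective varieties*, Proc. Lond. Math. Soc. 126 (2023).

[W] M. N. Walsh, *Bounded rational points on curves*, arXiv:1308.0574; Int. Math. Res. Not. (2015).
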